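\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\red}{{\mathrm{red}}}
\newcommand{\bl}{\bar\lambda}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
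\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Nef dimension in positive characteristic]
{Log minimal models of nef dimension at most three
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a log minimal model of arbitrary dimension in
characteristic $p>0$, admitting a log resolution. We prove that $K+B$
is semi-ample if its nef dimension is at most two, and that its Iitaka
and numerical dimensions equal three if its nef dimension is three and
$p>3$.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper concerns Log Abundance in positive characteristic, for
varieties of arbitrary dimension. By a {\em log minimal model} we mean a
projective Kawamata log terminal pair $(X,B)$ with $K+B$ nef. As in
\cite{KMM}, the existence of a log resolution is part of the definition.
A smooth variety with nef canonical divisor is thus an example. Log
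Abundance predicts that $K+B$ is semi-ample. In particular it should be
{\em good}: its Iitaka dimension $\kappa$, numerical dimension $\nu$ and
nef dimension $n$ should coincide.

Ambro \cite{Am} proved semi-ampleness over $\mathbb C$ when $n\le 3$.
In characteristic zero the whole conjecture has since been proved by
OpenAI \cite{OA1}; see also \cite{HJL}. In characteristic $p$, Log
Abundance is known for threefolds if $p>3$. Witaszek \cite{Wi} and Xu
\cite{Xu1} treated nef dimension at most two, Xu \cite{Xu2} the case
$\nu=2$, and OpenAI \cite{OA2} the case $\nu=1$, which Bernasconi,
Witaszek and Xu \cite{BWX} also settled for $p>42$. In higher dimension,
the numerically trivial case has been studied under $F$-regularity
hypotheses \cite{EP,FZ}. Our main result reaches Ambro's range of nef
dimensions in positive characteristic.

\begin{thm}\label{main}
Let $(X,B)$ be a log minimal model, of any dimension, over an
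algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item If $n(K+B)\le 2$, then $K+B$ is semi-ample.
\item If $n(K+B)=3$ and $p>3$, then $\kappa(K+B)=\nu(K+B)=3$.
\end{enumerate}
\end{thm}

We do not assume that $K+B$ is effective, that its index is prime to
$p$, or that $(X,B)$ is $F$-pure. The variety may be uniruled, and the
general fibre of the nef reduction may be non-normal or non-reduced.
In case (2) the conclusion falls short of Ambro's: we prove that $K+B$
is good, but not that it is semi-ample.

\begin{cor}
In characteristic $p>3$, all $4$-dimensional log minimal models are good
if and only if $K+B$ is big for those of nef dimension $4$.
\end{cor}

Ambro descends $K+B$ to a divisor $L$ on the base $Y$ of its nef
reduction, and uses Hodge theory to identify $L$ with the semi-positive
part of a log canonical divisor of $Y$. We keep this plan, but such an
adjunction formula is not available in characteristic $p$. Its
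substitute is Theorem~\ref{cbf}, which compares $L$ with the canonical
divisors of {\em all purely inseparable quotients} of $Y$. The proof
filters the section ring of the generic fibre by slopes, and turns the
filtration into a valuation whose discrepancy is controlled by
Wronskians.

Several ideas are borrowed. Determinants of jets are central to
\cite{HJL}, and slope filtrations of direct images to \cite{CoP,EP}.
Proposition~\ref{key} uses Berkovich's construction of multiplicative
seminorms \cite{Be}, and measures discrepancies by Jacobians, as Temkin
does \cite{Te}. Quotients by destabilizing foliations go back to Miyaoka
and Shepherd-Barron \cite{SB}. The link between semi-positive metrics and
unitary monodromy, used in Theorem~\ref{tors}, appears over $\mathbb C$ in
Koike's work \cite{Ko}. Further credits are given in the text.

\section{Preliminary}

The ground field $k$ is algebraically closed, of characteristic $p>0$.
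The nef dimension is computed after an uncountable extension of $k$, and
the conclusions of Theorem~\ref{main} descend, so we assume $k$
uncountable. We write $\Fr$ for the absolute Frobenius. Resolution of
singularities \cite{CP} is used only in dimension at most three.

\subsection{Log pairs}
A pair $(X,B)$ is {\em klt} if $X$ is normal, $B$ is an effective
$\Q$-divisor, $K+B$ is $\Q$-Cartier, and there is a projective birational
morphism $\tilde X\to X$ from a regular scheme on which the crepant
divisor $\tilde B$ has simple normal crossings and coefficients less
than $1$.

We use the following case of descent on perfect schemes
\cite[Theorem 4.1]{BS}.
\begin{itemize}
\item[(D)] Let $W'\to W$ be a finite surjective morphism of projective
schemes and $M$ a line bundle on $W$. If a section of $M|_{W'}$ takes the
same value at any two points with the same image, then some $p^e$-th
power of it descends to $W$.
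\end{itemize}

\subsection{Slopes}\label{slopes}
Let $Y$ be a normal projective variety of dimension $n\le3$, and let
$\alpha\not\equiv0$ be a product of $n-1$ nef $\Q$-Cartier classes. A
prime divisor $P$ is {\em null} if $P\cdot\alpha=0$. A {\em null divisor}
is a rational combination, with arbitrary signs, of null primes. Let
$\ell\colon\operatorname{Cl}(Y)\to\Q$ be a homomorphism vanishing on null
primes, and set
$$
\deg\cF=\bigl(c_1(\cF)\cdot\alpha,\ \ell(c_1(\cF))\bigr)\in\Q^2,
$$
ordered lexicographically. Effective divisors have non-negative degree.
{\em Unless $\ell$ is mentioned we take $\ell=0$} and omit the second
coordinate. Coherent sheaves are considered modulo torsion, and away from
null primes and subsets of codimension two.

A sheaf is {\em pure} if all its Frobenius pull-backs are
$\alpha$-semistable. Pure sheaves of a given $\alpha$-slope form an
abelian category of finite length. Since the length is at most the rank,
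the Jordan--H\"older factors of a high Frobenius pull-back stay simple
under further pull-backs. We call them the {\em strong factors}.

\begin{itemize}
\item[(S1)] For $e\gg0$, the Harder--Narasimhan factors of
$\Fr^{e*}\cF$ stay semistable under further pull-backs. Their slopes,
divided by $p^e$, will be called {\em the slopes} of $\cF$. The extreme
ones are $\mu_{\min}(\cF)$ and $\mu_{\max}(\cF)$.
\item[(S2)] $\mu_{\min}$ and $\mu_{\max}$ are additive on tensor products.
\item[(S3)] A lower bound for $\mu_{\min}$ passes to extensions, and to
the target of a generically surjective map. For $\ell=0$, slopes are
compatible with finite covers.
\item[(S4)] If two consecutive slopes of $\cF$ differ by more than
$\mu_{\max}(\Omega_Y)/p\ge0$, the corresponding step of the filtration
comes from a subsheaf of $\cF$.
\end{itemize}

For $\ell=0$, (S1) is \cite[Theorem 2.7]{Lr}, applied on a resolution.
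For general $\ell$ it remains to treat a pure sheaf. The normalized
degree of a subobject of any of its pull-backs is a subsum of those of
the strong factors. So only finitely many values occur, and (S1) follows.
Property (S2) is the theorem of Ramanan and Ramanathan \cite[\S3]{RR}. Its
proof uses only that the degree is additive and non-negative on effective
divisors, so it applies for every $\ell$. Property (S3) is standard. In
(S4), the second fundamental form of the canonical connection of
$\Fr^{e*}\cF$ vanishes on the given step for each $e\ge1$, and Cartier
descent applies.

A {\em quotient} of $Y$ is a normal variety $Y'$ with a finite, purely
inseparable surjection $Y\to Y'$. Degrees on $Y'$ are computed after
pull-back to $Y$. We say that $Y$ is {\em flat} if $\Omega_Y$ is pure and
$K_Y\cdot\alpha=0$.

\subsection{Wronskians}
Let $U$ be smooth of dimension $N$, let $\mathcal M$ be a line bundle and
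let $P^l(\mathcal M)$ be its bundle of $l$-jets. Put
$$
r=\binom{N+l}{N},\qquad M_l=\binom{N+l}{N+1}=\frac{lr}{N+1}.
$$
The determinant of the $l$-jets of sections $s_1,\dots,s_r$ is a section
$W_l(s)$ of $\mathcal M^{r}\otimes\omega_U^{M_l}$, and $W_l(us)=u^rW_l(s)$.
We write
$$
J(x_0,\dots,x_N)=W_1(x)=x_0^{N+1}\,d(x_1/x_0)\wedge\dots\wedge d(x_N/x_0).
$$
If $J(x)\ne0$, the monomials of degree $l$ in the $x_i$ satisfy
\begin{equation}\label{mono}
W_l\bigl((x^I)_{|I|=l}\bigr)=\pm J(x)^{M_l}.
\end{equation}
Indeed, their matrix of Hasse derivatives in the coordinates $x_i/x_0$ is
unitriangular.

\subsection{Threefolds}
Let $p>3$. The following results enter only in Theorem~\ref{main}(2).
\begin{itemize}
\item[(M1)] The cone theorem with bounded lengths, contractions and flips
are available for $\Q$-factorial dlt threefolds \cite{HX,Bi,BW,HW}. A
sequence of flips terminates if the threefold is terminal with no
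boundary, or if all the flips are negative for a fixed effective divisor
(\cite{Wa}; see \cite{HW,Xu1} for $p=5$).
\item[(M2)] A pseudo-effective canonical divisor of a smooth projective
threefold is $\Q$-linearly equivalent to an effective divisor
\cite[Theorem 1.4]{Xu1}.
\item[(M3)] The log canonical divisor of a projective lc threefold is
semi-ample if it is nef with $\nu=1$ \cite[Theorem 1.1]{OA2}.
\item[(M4)] On a smooth projective threefold $V$ there is no effective
divisor $G=\sum m_iG_i$ with all the following properties
\cite[\S2.1]{OA2}: its support is connected with simple normal crossings,
and $\gcd(m_i)=1$; it is nef, numerically trivial on each $G_i$, with
$\nu(G)=1$ and $n(G)=3$; the bundle $\cO_G(G)$ is torsion; and
$\omega_V^{p^b}\simeq\cO_V(\sum b_iG_i)$ near $G$, for some integers
$b\ge0$ and $b_i$.
\end{itemize}

\section{Filtrations and valuations}\label{filt}

Let $f\colon U\to Y$ be a dominant morphism of normal varieties over an
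algebraically closed field. Let $F\subset\KK$ be their function fields,
and $N=\dim U$. Let $B\ge0$ be such that $D=\iota(K_U+B)$ is Cartier for
some integer $\iota>0$. Assume that the generic fibre $X_\eta$ is
projective and that $(X_\eta,B)$ is klt. Let $H$ be a Cartier divisor on
$U$, very ample on $X_\eta$, whose section ring there is generated in
degrees at most one. Set
$$
\cE_{m,j}=f_*\cO_U(mH+jD),\qquad
R=\bigoplus_{m\ge0,\ j\in\Z}R_{m,j},\qquad R_{m,j}=(\cE_{m,j})_\eta .
$$
Wronskians are taken over the ground field, not over $F$, and only for
those $l$ with $\iota\mid M_l$. Since $B\ge0$, they are sections of
$rmH+(rj+M_l/\iota)D$. For subsheaves $\cF_i\subset\cE_{m,j}$, the natural
maps $f^*P^l_Y(\cF_i)\to P^l_U(mH+jD)$ show that $W_l$ is induced by an
$\cO_Y$-linear map
\begin{equation}\label{lin}
P^l(\cF_1)\otimes\dots\otimes P^l(\cF_r)\to\cE_{rm,\,rj+M_l/\iota}.
\end{equation}

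A {\em filtration} of a graded $F$-algebra is a function $\lambda$ from
homogeneous elements to $\R\cup\{\infty\}$, with $\lambda(0)=\infty$ and
$\lambda(F^\times)=0$, such that $\lambda(xy)\ge\lambda(x)+\lambda(y)$
and $\lambda(x+y)\ge\min(\lambda(x),\lambda(y))$. Then
$\bl(x)=\lim\lambda(x^k)/k$ is again a filtration. A {\em valuation} is a
filtration which is finite on non-zero elements and additive on products.
A valuation of $R$ extends to homogeneous fractions, and so has a centre
on $X_\eta$.

\begin{prop}\label{key}
Let $R'\subset R$ be a graded $F$-subalgebra, closed under Wronskians and
containing a non-zero homogeneous ideal of $R$. Let $\lambda$ be a
filtration of $R'$ such that $\bl$ is finite on non-zero elements and
\begin{equation}\label{wr}
\lambda(W_l(s_1,\dots,s_r))\ge\sum\lambda(s_i)-o(M_l),
\end{equation}
uniformly in the $s_i$. Then there is a homogeneous $g\ne0$ with
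$gR\subset R'$ and the following property. For each homogeneous
$0\ne s\in gR$ there is a valuation $v$ of $R$ such that:
\begin{itemize}
\item[(i)] $v\ge\bl$ on $R'$, and $v(s)=\bl(s)$.
\item[(ii)] If $\omega$ generates $D$ at the centre of $v$, then
$v(\omega)\ge0$, with strict inequality unless $v$ is trivial on $\KK$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $g$ with $gR\subset R'$, of ample degree, such that the affine set
$X_g=\{g\ne0\}\subset X_\eta$ is regular and disjoint from $B$. Fix
$e=M_{l_0}>0$ divisible by $\iota$. Applying \eqref{wr} to \eqref{mono},
dividing by $M_l$ and letting $l\to\infty$, we find that $v=\bl$ satisfies
\begin{equation}\label{jac}
v(J(x)^e)\ge e\sum v(x_i).
\end{equation}

Let $v=\bar v$ be a filtration satisfying \eqref{jac}, and let
$v(u)<\infty$. The increasing limit
$$
v_u(x)=\lim_k\bigl(v(xu^k)-kv(u)\bigr)
$$
is a filtration with $v_u=\bar v_u\ge v$. It satisfies \eqref{jac},
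because $J(ux)=u^{N+1}J(x)$. Consider the filtrations $v=\bar v\ge\bl$
which satisfy \eqref{jac} and $v(sx)=\bl(s)+v(x)$ for all $x$. This set
contains $\bl_s$, and is stable under suprema of chains and under
$v\mapsto v_u$. A maximal element $v$ has $v_u=v$ whenever $v(u)<\infty$.
So it is additive on products. As $v(s)<\infty$, also $v(g)<\infty$, and
$v$ extends to $R'[1/g]=R[1/g]$, where \eqref{jac} still holds.

The elements with $v=\infty$ define a point $\xi\in X_g$. If $\xi$ is not
the generic point, there are regular functions $z_1,\dots,z_N$ with
$z_1(\xi)=0$ and with differentials independent at $\xi$, because the
ground field is perfect. This contradicts \eqref{jac} for
$(1,z_1,\dots,z_N)$. Thus $v$ is a valuation.

At the centre of $v$ on a log resolution, choose local parameters which
include equations of the components of $\tilde B$. Complete them to
regular functions $z_1,\dots,z_N$ with independent differentials. Up to a
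unit, $(dz_1\wedge\dots\wedge dz_N)^\iota=\omega\prod z_i^{\iota b_i}$
with all $b_i<1$. Now \eqref{jac} gives
$v(\omega)\ge\iota\sum(1-b_i)v(z_i)$, which proves (ii).
\end{proof}

Let $Y$ be as in \S\ref{slopes}. We call $f$ {\em bounded} if, away from
null primes, $\cE_{m,j}$ lies in the direct image of $(m+|j|)H'$, for a
fixed Cartier divisor $H'$ on a normal projective compactification of $U$
over $Y$. In this case we define the {\em slope filtration} of $R$ by
$$
\lambda(s)=\sup\{\mu_{\min}(\cF);\ \cF\subset\cE_{m,j},\ s\in\cF_\eta\}.
$$
It is a filtration by (S2) and (S3). Moreover $\lambda(s^k)=O(k)$ for
$s\ne0$. To see this, take a multisection of $f$ on which $s$ does not
vanish identically. The pull-back to it of any $\cF$ containing $s^k$ maps
non-trivially to $k(m+|j|)H'$, and (S3) applies.

We say that $Y$ has {\em almost nef jets} if
$\mu_{\min}(P^l(\cF))\ge\mu_{\min}(\cF)-o(l)$, uniformly in $\cF$. This
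holds if $\mu_{\min}(\Omega_Y)\ge0$. By \eqref{lin}, it implies that the
slope filtration satisfies \eqref{wr}.

\section{Nef reduction}

A nef divisor $M$ on a normal projective variety has a {\em nef
reduction} \cite{nr,CTX}. This is a rational fibration, proper over the
generic point of its base, such that $M$ is numerically trivial on the
general fibres and positive on every non-contracted curve through a very
general point. The dimension of the base is $n(M)$.

\begin{defn}
A nef $\Q$-Cartier divisor $M$ has {\em property} (T) if it is torsion on
every closed subscheme on which it is numerically trivial.
\end{defn}

Property (T) is equivalent to the following two conditions.
\begin{itemize}
\item[(T1)] For every morphism from a smooth projective curve of
$M$-degree zero, the pull-back of $M$ is torsion.
\item[(T2)] The monodromy of (a multiple of) $M$ around every closed chain
of such curves is a root of unity.
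\end{itemize}
Indeed, let $M|_W\equiv0$, and let $W'$ be the normalization of $W_\red$.
Restriction to general complete intersection curves shows, by (T1), that a
multiple of $M$ is trivial on $W'$. The two pull-backs of a trivialization
to $(W'\times_WW')_\red$ differ by finitely many constants. By (T2) these
become $1$ after rescaling and taking a power, and (D) applies. The
converse is clear. It follows that (T) is preserved by pull-backs, and
descends along surjective morphisms with connected fibres.

\begin{thm}\label{tors}
If $(X,B)$ is a log minimal model, then $K+B$ has property {\rm(T)}.
\end{thm}

\begin{proof}
We check (T1) and (T2) on a log resolution $\tilde X$.

{\em Step 1}: Choice of a model. The pair, its resolution and the given
curves and points are defined over $k_1=\overline{\mathbb F}_p(S)$, for a
normal projective variety $S$ of dimension at least two. Let $C\subset S$
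be a geometric generic complete intersection curve of positive genus, and
let $F\supset k_1$ be its function field. An element of $k_1^\times$
without zeros on $C$ is a root of unity. A $k_1$-point of an abelian
variety whose N\'eron--Tate height over $F$ is zero is torsion, by the
Lang--N\'eron theorem \cite[Chapter 6, \S5]{La}.

Take a normal projective model $U\to C$ of $X_F$, on which
$D=\iota(K+B)$ and a sufficiently ample $H$ extend to line bundles. Adding
fibres to $D$ and $H$, we are in the situation of \S\ref{filt}, and the
slope filtration is at least $1$ on a basis of $R_{1,0}$. The curve $C$ has
almost nef jets.

{\em Step 2}: For $x\in\tilde X(\bar F)$, an integer $t>0$ and
$\epsilon>0$, there is a non-zero section $\sigma$ of some $m(H+tD)$ on $U$
whose multiplicity $a$ at $x$ is at most $\epsilon m$.

Let $s\in R_{m,j}$ with $j\ge0$, and apply Proposition~\ref{key} to $gs$.
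At the centre of $v$ write $s=uh^m\omega^j$, with $u$ regular and $h$ in
the chosen basis. Then
$$
\bl(gs)=v(g)+v(s)\ge\bl(g)+m.
$$
Since $H+tD$ is ample on $X_F$, we may take $m$ large, $s(x)\ne0$, and
the degree of $gs$ proportional to $(1,t)$. A high power of $gs$ then lies
generically in a globally generated subsheaf. So it is an $F$-linear
combination of global sections, and one of them is the required $\sigma$.

After a finite base change, $x$ is a section $\Gamma$ of a model of
$\tilde X$ which maps to $U$ and is smooth over the base along $\Gamma$
\cite[\S3.1]{BLR}. The leading term of $\sigma$ is a non-zero section of
$\Sym^aN_\Gamma^\vee\otimes\cO_\Gamma(m(H+tD))$. Its order of vanishing at
a point $c$ satisfies
\begin{equation}\label{lead}
0\le\operatorname{ord}_c\le m(H+tD)\cdot\Gamma+a\mu_{\max}(N_\Gamma^\vee).
\end{equation}
Letting $\epsilon\to0$ and then $t\to\infty$, we obtain
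$D\cdot\Gamma\ge0$.

{\em Step 3}: Proof of (T1). Take a regular projective model over $C$ of
the given curve, mapping to $U$. Choose an effective vertical $\Q$-divisor
$V$ such that $D+V$ has degree zero on all vertical curves. By Step 2,
$D+V$ is nef. But $(D+V)^2$ is a negative multiple of the N\'eron--Tate
height of $D$. This height is therefore zero.

{\em Step 4}: Proof of (T2). We may assume that $D$ is trivial on each
curve of the chain. Fix $c\in C$, and work with points over the completed
algebraic closure of $F$ at $c$. The model $U$ defines norms on $H$ and
$D$, for which global sections have norm at most $1$. For an open set $O$
of points of $\tilde X$, put
$$
\Phi(O)=\limsup_{t\to\infty}\ \sup_{m,\sigma}\ \sup_{O}
\frac{\log\|\sigma\|}{mt}\le0,\qquad \phi(x)=\inf_{O\ni x}\Phi(O),
$$
where $\sigma$ runs through $H^0(U,m(H+tD))$. By \eqref{lead} and Cauchy's
inequality, $\phi(x)>-\infty$ for $x\in\tilde X(\bar F)$.

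Let $\gamma\colon W\to\tilde X$ be a curve of the chain, and let $e$
trivialize $\gamma^*D$. We claim that
$\psi=\phi\circ\gamma-\log\|e\|$ is constant. Let $w\ne w'$ be points of
$W$. Choose an affine open set containing their images, on which $H$ and
$D$ are trivial and which has an \'etale map $z$ to affine space. Choose a
rational function $u$ on $W$, finite at $w$, whose only zero is $w'$, and
which has a pole at every point mapping outside this open set. Set
$W_\rho=\{|u|\le\rho\}$. Given a neighbourhood $O$ of $\gamma(w')$, take
$\rho<|u(w)|$ so small that $\gamma(W_\rho)$ lies in a ball inside $O$ and
$\|e\|$ is constant on $W_\rho$. Let $\rho'>|u(w)|$.

For every small vector $\delta$, Hensel's lemma lifts $z\circ\gamma+\delta$
to an analytic map $\gamma_\delta\colon W_{\rho'}\to\tilde X$, uniformly
close to $\gamma$. The points $\gamma_\delta(w)$ fill a neighbourhood of
$\gamma(w)$. The trivializations identify the pull-backs of $H$ and $D$ by
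$\gamma_\delta$ and by $\gamma$, isometrically if $\delta$ is small. Write
$\gamma_\delta^*\sigma=\Theta h^me^{mt}$, where $h$ trivializes $H$. The
maximum principle on $\{\rho\le|u|\le\rho'\}$ gives the three circles
inequality
$$
\log|\Theta(w)|\le(1-\theta)\sup_{W_\rho}\log|\Theta|
+\theta\sup_{W_{\rho'}}\log|\Theta|,\qquad
\theta=\frac{\log(|u(w)|/\rho)}{\log(\rho'/\rho)}.
$$
Divide by $mt$ and let $t\to\infty$. The contribution of $h$ disappears,
and we get
$$
\psi(w)\le(1-\theta)\bigl(\Phi(O)-\log\|e(w')\|\bigr)
+\theta\sup_W(-\log\|e\|).
$$
Letting $\rho'\to\infty$ and then shrinking $O$ gives
$\psi(w)\le\psi(w')$. This proves the claim.

Summing the differences of these finite constants around the chain, we
see that the monodromy has absolute value $1$ at $c$. As $c$ is arbitrary,
it is a root of unity.
\end{proof}

\begin{lem}\label{desc}
Let $M$ be a nef divisor with property {\rm(T)} and $n(M)\le3$, on a
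normal projective variety $X$. There are a birational morphism
$\pi\colon X'\to X$ and an equidimensional contraction $f\colon X'\to Y$
onto a smooth projective variety, which resolve the nef reduction, with
$\pi$ an isomorphism near the generic fibre, such that
$\pi^*M\sim_\Q f^*L$. The divisor $L$ is nef, has property {\rm(T)}, and
$n(L)=\dim Y$. If $n(M)\le1$, or if $n(M)=2$ and $L$ is big, then $M$ is
semi-ample.
\end{lem}

\begin{proof}
Flatten the nef reduction, resolve the base and normalize. By (T), $M$ is
torsion on the general closed fibres, hence on the generic fibre, since $k$
is uncountable. Thus $\pi^*M$ is $\Q$-linearly equivalent to a nef vertical
divisor. This is a pull-back by Zariski's lemma. The properties of $L$
follow, as does the case $n(M)\le1$. A nef and big divisor on a surface is
semi-ample if it is torsion on the union of the curves of degree zero
\cite[Theorem 0.2]{Ke}.
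\end{proof}

The next lemma is classical in substance; compare \cite{To}.

\begin{lem}\label{surf}
Let $M$ be a nef $\Q$-divisor on a smooth projective surface $S$, with
$\nu(M)=1$ and $K_S\cdot M\le0$. Then $M$ is numerically equivalent to an
effective divisor. If $M$ has property {\rm(T)}, it is semi-ample.
\end{lem}

\begin{proof}
By Lemma~\ref{desc}, for the second assertion it suffices to show
$n(M)=1$. If $K_S\cdot M<0$, Riemann--Roch gives $\kappa(M)=1$. Otherwise,
contract the $M$-trivial $(-1)$-curves. Then $K_S+tM$ is nef for $t\gg0$,
and $K_S\equiv aM$ by the Hodge index theorem. If $a\ge0$, the
classification of surfaces shows that $M$ is numerically proportional to
the fibre of a genus one fibration. If $a<0$, then $S$ is rational or
geometrically ruled over an elliptic curve.

In the rational case there is $G\in|-K_S|$, and $M\sim_\Q-G/a$. Under (T)
there is a least $q\ge1$ with $H^0(\cO_G(qG))\ne0$. Since
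$\chi(\cO_G(jG))=0$, induction gives $H^1(S,jG)=0$ for $0\le j<q$. Hence
$h^0(S,qG)\ge2$.

In the ruled case the defining bundle is semistable. After base change by
an isogeny, $S$ becomes $\mathbb P(\cO\oplus P)$ with $\deg P=0$, and $M$
is numerically proportional to either distinguished section. Its
restrictions to the two sections differ by a non-zero multiple of $P$.
Under (T), $P$ is thus torsion, and $n(M)=1$.
\end{proof}

\section{Inseparable quotients}

In this section $Y$ is as in \S\ref{slopes}, of dimension $2$ or $3$.
Either $\ell=0$, or $Y$ is flat and only flat quotients are considered. In
both cases the slopes of $\Omega_Y$ lie on one coordinate axis of $\Q^2$.
We treat them as numbers, and read error terms on the same axis. Let $I$ be
the ideal of the diagonal in $P^l=P^l(\cO_Y)$.

\begin{lem}\label{quot}
Assume that $\deg K_{Y'}\ge0$ for every quotient $Y'$ of $Y$. After
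replacing $Y$ by a quotient, one of the following holds.
\begin{itemize}
\item[(i)] $\mu_{\min}(\Omega_Y)\ge0$.
\item[(ii)] There are $\Lambda>0$ and ideals $\mathfrak a_l\subset I$ of
$P^l$, not generically contained in $I^2$, such that, uniformly in $\cF$
and $b\ge0$,
$$
\mu_{\min}(\mathfrak a_l^bP^l(\cF))\ge\mu_{\min}(\cF)+b\Lambda-o(l).
$$
\end{itemize}
In either case $Y$ has almost nef jets.
\end{lem}

\begin{proof}
Suppose (i) fails. Let $t_1\ge\dots\ge t_n=-\Lambda$ be the slopes of
$T_Y$. Then $t_1>0$, and $\Lambda>0$ because $\sum t_i\le0$. We construct
a $p$-closed foliation $\mathcal T\subset T_Y$.

(a) If $t_1-t_2>\Lambda/p$, which is automatic for $n=2$, then (S4) gives
a saturated subsheaf $\mathcal T$ of rank one and degree $t_1$. It is
$p$-closed, since $pt_1>t_2$.

(b) Otherwise $n=3$ and $t_2>-\Lambda/p$. Then $t_2-t_3>\Lambda/p$, and
(S4) gives a saturated $\mathcal T$ with slopes $t_1,t_2$. It is involutive
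and $p$-closed, since $t_1+t_2$ and $pt_2$ exceed $t_3$. Its conormal sheaf
$\cG\subset\Omega_Y$ has rank one and degree $\Lambda$.

For $Y'=Y/\mathcal T$ there is an exact sequence in codimension one
\cite{Ek}
\begin{equation}\label{eke}
0\to\Fr^*\mathcal T^\vee\to\Omega_{Y'}|_Y\to\Omega_Y\to\mathcal T^\vee\to0 .
\end{equation}
In both cases $\mu_{\max}(\Fr^*\mathcal T^\vee)<\Lambda$, so $\Lambda$ does
not increase. If $Y$ is flat, so is $Y'$. In case (a), $\deg K$ drops by
$(p-1)t_1$.

Repeat the construction, and suppose that (i) is never reached. We get a
tower $Y=Y_0\to Y_1\to\cdots$; write $\Omega_i=\Omega_{Y_i}|_Y$. The
degrees of the canonical and conormal sheaves lie in a fixed discrete
group. For $\ell=0$ this is clear. In the flat case it holds because, by
\eqref{eke}, the strong factors of $\Omega_i$ are Frobenius pull-backs of
those of $\Omega_Y$. Hence (b) occurs infinitely often, and $\Lambda$ is
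eventually constant. We may assume it is constant from the start.

Let $i$ be a step of type (b), preceded by $e\ge1$ such steps, and put
$q=p^e$. The map $\Omega_i\to\Omega_Y$ has rank at most one. It is non-zero
on $\cG_i$, because all the kernels in \eqref{eke} have slopes less than
$\Lambda$. So generically $\Omega_i=\cG_i\oplus\cN_i$, where $\cN_i$ is the
kernel. From $\deg\cN_i\ge-\Lambda$ and $\mu_{\max}(\cN_i)\le\Lambda$ we
get $\mu_{\min}(\cN_i)\ge-2\Lambda$.

Choose $y\in k(Y_i)$ which is not a $p$-th power in $k(Y)$. A step $j<i$
of type (b) replaces $k(Y_j)$ by $k(Y_j)^p(y)$. Hence
$k(Y_i)\subset k(Y)^q(y)$. Let $I_i\subset I$ be generated by the diagonal
ideal of $Y_i$. At the generic point, the Taylor expansion of a function on
$Y_i$ is congruent modulo $I^q$ to a polynomial in
$1\otimes y-y\otimes1$. So the image of $\cN_i$ under
$\Omega_i\to I_i/II_i$ is generically spanned by elements of $I_i\cap I^q$.

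Filter $P^l$ by the ideals $I_i^aI^c+I_i^{a+1}$. The graded pieces are
killed by $I$, and are generically zero unless $c$ is bounded in terms of
$i$. They are generically generated by the sheaves
$$
\cG_i^{\otimes(a-j)}\otimes\cN_i^{\otimes j}\otimes\Omega_Y^{\otimes c},
\qquad j\le l/q .
$$
Their slopes are therefore at least $-2\Lambda l/q-O_i(1)$. As $q$ is
arbitrarily large, $P^l$ has a filtration by ideals whose graded pieces are
killed by $I$ and have slopes at least $-o(l)$.

Finally, let $\mathfrak a_l=I_i$ for a step $i$ of type (b) with $q>l$.
Then $\mathfrak a_l/I\mathfrak a_l$ is generically generated by $\cG_i$.
Multiplying the filtration just found by $\mathfrak a_l^bP^l(\cF)$ proves
(ii).
\end{proof}

\section{Lc-trivial fibrations}\label{lct}

Let $(X,B)$ be a log minimal model of nef dimension $n\in\{2,3\}$, with
$p\ge n$. Theorem~\ref{tors} and Lemma~\ref{desc} give
$$
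X\overset{\pi}{\longleftarrow}X'\overset{f}{\longrightarrow}Y,
\qquad \pi^*(K+B)\sim_\Q f^*L .
$$
{\em We assume that $L$ is not big}, and aim at a contradiction.

Let $H$ be sufficiently ample on $X$, and $d_0=\dim X-n$. The divisor
$A=f_*(\pi^*H^{d_0+1})$ is nef, since $f$ is equidimensional, and big,
since $\pi^*H$ is nef and big. Put
$$
\alpha=L^{n-1}\ \text{ if }\nu(L)=n-1,\qquad
\alpha=L\cdot A\ \text{ if }n=3,\ \nu(L)=1 .
$$
Then $\alpha\not\equiv0$ and $L\cdot\alpha=0$. By the projection formula, a
prime divisor $P$ is null if $f^*P$ is $\pi$-exceptional.

A {\em base} is a normal projective variety obtained from $Y$ by a sequence
of quotients and blow-ups. The $\Q$-divisors $L$ and $A$ descend or pull
back to every base, where $L$ retains property (T) and nef dimension $n$.
Exceptional divisors of blow-ups are null, so blow-ups preserve flatness.

Every base satisfies $K\cdot\alpha\ge0$. Otherwise, on a resolution, there
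are general complete intersection curves $C$ with $K\cdot C<0$ and
$(L\cdot C)/(-K\cdot C)$ arbitrarily small. Bend-and-break
\cite[II.5.8]{Kol} then gives $L$-trivial curves through very general
points.

For any base $Y$, let $U\subset X$ be the domain of $X\dashrightarrow Y$,
and choose $\iota$ such that $\iota L$ is Cartier and $D\sim f^*(\iota L)$
on $U$. We are in the situation of \S\ref{filt}. The morphism $U\to Y$ is
bounded. Indeed, the divisors of the normalized graph which are missing
from $U$ are vertical, and over each non-null prime $P$ at least one
component of the fibre is present in $U$. A section of $mH$ regular along
that component has poles of order $O(m)$ along the others. This is Izumi's
theorem \cite{Re} at the vertex of the relative cone over $\cO_{Y,P}$. For
the same reason the sheaves $\cK_m=f_*\omega_U(mH)$ are coherent away from
null primes.

Let $\omega\in R_{0,1}$ be the unit given by a rational section of
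$\iota L$.

\begin{lem}\label{spec}
If the base $Y$ has almost nef jets, there are $c\in\R$ and a homogeneous
$g\ne0$ such that the slope filtration satisfies $\bl(s)\le mc$ for all
$0\ne s\in R_{m,j}$, with equality if $s\in gR$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{key} to $s\in gR$. Since $L\cdot\alpha=0$, we have
$\lambda(\omega^{\pm1})\ge0$, hence $v(\omega)=0$. So $v$ is trivial on
$\KK$, and equals $mc_v$ on $R_{m,j}\setminus0$ for some $c_v$. Thus
$\bl\le mc_v$ everywhere, with equality at $s$. It follows that $c_v$ does
not depend on $s$.
\end{proof}

\begin{thm}\label{cbf}
{\rm(1)} There is a flat base.

{\rm(2)} Let $Y$ be a flat base, and let
$\ell\colon\operatorname{Cl}(Y)\to\Q$ vanish on null primes. If
$\ell(K_{Y'})\ge0$ for every flat quotient $Y'$ of $Y$, then $\ell(L)\ge0$.
\end{thm}

\begin{proof}
(1) Take $Y$ as in Lemma~\ref{quot}, and suppose it is not flat. Take $c,g$
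from Lemma~\ref{spec}, and $x_0,\dots,x_N\in gR$ of degree $(d,0)$ with
$J(x)\ne0$. The monomials $x^I$ of degree $l$ lie generically in a subsheaf
$\cF\subset\cE_{ld,0}$ with $\mu_{\min}(\cF)\ge ldc-o(l)$. By \eqref{mono},
$P^l(\cF)\otimes\KK$ surjects onto the $r$-dimensional space $V$ of
$l$-jets at the generic point of $U$. Let $b=\lfloor\delta l\rfloor$ for a
small $\delta>0$. We define sheaves $\cQ\subset\cP$, a space $V'$ and an
operator $t$ on it.

In case (ii), let $\cP=P^l(\cF)$, $\cQ=\mathfrak a_l^b\cP$ and $V'=V$. Take
$t$ in the generic stalk of $\mathfrak a_l$, outside $I^2$. By generic
flatness and Chevalley's lemma, the order of $t$ as a jet on $U$ is bounded
independently of $l$. So $\dim V'/tV'=O(l^{N-1})$.

In case (i), there is a non-zero $\cG\subset\Omega_Y$ with
$\mu_{\min}(\cG)>0$. Indeed, either $\Omega_Y$ itself will do, or its least
slope is zero and one of its gaps is at least
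$\mu_{\max}(\Omega_Y)/(n-1)$, so that (S4) applies. Let
$$
\cP=\gr_IP^l(\cF)=\bigoplus_{a\le l}\Sym^a\Omega_Y\otimes\cF,\qquad
\cQ=\cG^b\cP,\qquad V'=\gr_IV,
$$
and let $0\ne t\in\cG_\eta$. We have $\dim V/IV=O(l^{N-n})$, and the
remaining $n-1$ variables give $O(l^{n-1})$ monomials. So again
$\dim V'/tV'=O(l^{N-1})$. The determinant of a family of vectors adapted to
a filtration depends only on their leading terms. Hence \eqref{lin} induces
a map on $\cP^{\otimes r}$, which is generically the determinant in $V'$.

In both cases $\cP$ spans $V'$, and the span of $\cQ$ contains $t^bV'$. For
$\delta$ small and fixed, this span has dimension at least $r/2$. So the
map \eqref{lin} is non-zero on a tensor product of $r$ factors $\cP$ or
$\cQ$, at least half of which are $\cQ$. Now
$\mu_{\min}(\cP)\ge ldc-o(l)$ and
$\mu_{\min}(\cQ)\ge ldc+\delta'l-o(l)$, for a fixed $\delta'>0$. For large
$l$ the image is a non-zero subsheaf of $\cE_{rld,\,M_l/\iota}$ with
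$\mu_{\min}>rldc$. This contradicts Lemma~\ref{spec}.

(2) By Lemma~\ref{quot}, we may pass to a flat quotient which has almost
nef jets for the degree defined by $(\alpha,\ell)$.

{\em Step 1}: In this step slopes refer to $\alpha$ alone. Take $c,g$ from
Lemma~\ref{spec}. By (S4), Harder--Narasimhan factors on $Y$ are pure, so
$\mu_{\max}(\cE_{m,j})\le mc$. Let $\cE'_{m,j}\subset\cE_{m,j}$ be the part
of slope exactly $mc$, and let $R'$ be the sum of the generic stalks of
these sheaves. It is a subalgebra containing $\omega^{\pm1}$. It is closed
under Wronskians, by \eqref{lin} and flatness. We claim that it contains a
non-zero ideal of $R$.

Let $s,x_0,\dots,x_N\in gR$ have second degree zero, with $J=J(x)\ne0$, and
let $m$ be the degree of $y=sx_0\cdots x_N$. For $q=p^e$, the Cartier
operator $\Fr^e_*\cK_{qm}\to\cK_m$ sends $y^{q-1}sJ$ to $sJ$. Since
$\bl(y)=mc$, the first element lies in a subsheaf with
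$\mu_{\min}\ge qmc-o(q)$. Moreover
$\mu_{\min}(\Fr_*\cF)\ge\mu_{\min}(\cF)/p$ for every $\cF$, because
$\Fr^*\Fr_*\cF$ is a quotient of some $P^l(\cF)$. So $sJ$ lies in
subsheaves of $\cK_m$ with $\mu_{\min}\ge mc-o(1)$. As $\cK_m$ has finitely
many slopes, it lies in one with $\mu_{\min}\ge mc$. Multiplying $\iota$
such elements, we get $g^\iota J^\iota R\subset R'$.

{\em Step 2}: For $s\in R'_{m,j}$ set
$$
\lambda'(s)=\sup\{t;\ s\in\cF_\eta,\ \cF\subset\cE'_{m,j},\
\mu_{\min}(\cF)=(mc,t)\}.
$$
This is a filtration satisfying \eqref{wr}. We check that
$\lambda'(s^k)=O(k)$ for $s\ne0$. We may assume $j=0$.

Choose $h\ne0$ of degree $(d-1,0)$, with $d>1$ and $hR\subset R'$. Let
$\cV_k\subset\cE'_{kd,0}$ be the image of $(\cE'_{d,0})^{\otimes k}$. Its
generic stalk contains $h^kR_{k,0}$. The strong factors of $\cE'_{d,0}$ are
strongly semistable for both $\ell$ and $-\ell$, and by (S2) so are their
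tensor products. Hence all strong factors of $\cV_k$ have $\ell$-slope
$O(k)$. For a non-zero pure subobject $\cF\subset\cE'_{md,0}$, let
$$
\cA=\ker\bigl(\cV_{m(d-1)}\to
\mathcal Hom(\cF,\cE'_{md^2,0}/\cV_{md})\bigr).
$$
This is a pure subobject, and it is non-zero since it contains $h^{md}$.
The non-zero map $\cA\otimes\cF\to\cV_{md}$ gives
$\mu_{\min}(\cF)\le\mu_{\max}(\cV_{md})-\mu_{\min}(\cA)=(mdc,O(m))$, as
required.

{\em Step 3}: Proposition~\ref{key}, applied to $\lambda'$, gives a
valuation with
$$
0\le v(\omega)=-v(\omega^{-1})\le-\lambda'(\omega^{-1})\le\iota\,\ell(L).
\qedhere
$$
\end{proof}

\section{Reduction argument}

We keep the assumptions of \S\ref{lct}, with $n=3$ and $p>3$. We omit
pull-backs from the notation.

\begin{lem}\label{hodge}
On a smooth base, let $M$ be a $\Q$-divisor with $M\cdot\alpha\le0$. Assume
that $M$ is nef, or that it is effective and pseudo-effective on every
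prime divisor. Then, for some $c$, we have $M\equiv cL$ if $\nu(L)=1$, and
$M\cdot L\equiv cL^2$ if $\nu(L)=2$.
\end{lem}

\begin{proof}
If $\nu(L)=1$, write $A$ as an ample $A_0$ plus an effective divisor. If
$\nu(L)=2$, put $A_0=L$. In both cases $M\cdot L\cdot A_0=L^2\cdot A_0=0$
and $M^2\cdot A_0\ge0$. Apply the Hodge index theorem to the form
$x\cdot y\cdot A_0$, which is non-degenerate when $A_0$ is ample.
\end{proof}

The next argument follows the approach of Han and Liu to numerical
non-vanishing \cite{HL}.

\begin{lem}\label{thr}
If $Z$ is a smooth flat base, then $K_Z+\tau L$ is numerically equivalent
to an effective divisor for some rational $\tau\ge0$.
\end{lem}

\begin{proof}
By (M2) we may assume that $K_Z$ is not pseudo-effective. Run the
$K_Z$-MMP, first contracting $L$-trivial rays until $K+tL$ is nef for
$t\gg0$, and then with scaling of $L$. The first stage produces no fibre
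space, since $n(L)=3$. We reach a Mori fibre space $u\colon Z'\to T$ with
$K_{Z'}+\tau L'\equiv u^*M$, where $\tau>0$, $L'$ is the transform of $L$,
and $M$ is nef. On a common resolution, $K_Z+\tau L$ is numerically $u^*M$
plus an effective divisor. It remains to show that $M$ is numerically
effective. This is clear unless $T$ is a surface and $\nu(M)=1$.

In that case replace $T$ by a resolution, and consider the nef class
$\beta=u_*\alpha$. It is non-zero. Otherwise Lemma~\ref{hodge} would apply
to the pull-back of an ample divisor of $T$, and would make $L$ trivial on
the general fibres of $u$. Since $M\cdot\beta\le(K_Z+\tau L)\cdot\alpha=0$,
the class $\beta$ is a positive multiple of $M$. The generic fibre of $u$
is a smooth conic, as $p>2$. So $u^*\omega_T$ embeds in $\Omega^2$, and
flatness gives $K_T\cdot\beta\le0$. Lemma~\ref{surf} now applies to $M$.
\end{proof}

Let $Z$ be a smooth flat base and $\Delta$ a reduced null divisor with
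simple normal crossings. Run the $(K_Z+\Delta)$-MMP, using only $L$-trivial
rays. It terminates by (M1) and Lemma~\ref{thr}, and no fibre space occurs.
We obtain a $\Q$-factorial dlt pair $(Z',\Delta')$, to which $L$ descends,
with $K_{Z'}+\Delta'+tL$ nef for $t\gg0$. We call it an {\em $L$-minimal
model} of $(Z,\Delta)$. On a common resolution,
\begin{equation}\label{mm}
K_Z+\Delta=K_{Z'}+\Delta'+E,\qquad E\ge0 .
\end{equation}
The left hand side has $\alpha$-degree zero. So $E$ is null, and
Lemma~\ref{hodge} applies to $K_{Z'}+\Delta'+tL$.

\begin{thm}\label{three}
Let $(X,B)$ be a log minimal model of nef dimension $3$, with $p>3$. Then
$L$ is big.
\end{thm}

\begin{proof}
Suppose not. By Theorem~\ref{cbf}(1), we may fix a smooth flat base $Y$.

{\em Step 1}: $L$ is numerically equivalent to a null divisor.

Otherwise there is a functional $\ell$ on numerical classes which vanishes
on null primes, with $\ell(L)=-1$. Let $Y'$ be a flat quotient. By
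Lemma~\ref{thr} on a resolution of $Y'$, the class $K_{Y'}+\tau L$ is
numerically effective on $Y$. Its $\alpha$-degree is zero, so the effective
divisor is null. Thus $\ell(K_{Y'})=\tau\ge0$, contradicting
Theorem~\ref{cbf}(2).

Write $L\equiv G-G^-$, with $G,G^-$ effective, null and without common
components. Since $G\equiv L+G^-$, the divisor $G$ is pseudo-effective on
every prime divisor. Lemma~\ref{hodge} applies to it, and $c\ge1$.

{\em Step 2}: If $\nu(L)=1$, then $L$ is $\Q$-linearly equivalent to a
null divisor.

Here $G\equiv cL$, so $L$ is numerically trivial on the components of $G$.
Let $Y'$ be a flat quotient, and descend $G$ to it. Let $Z\to Y'$ be a log
resolution, and $(Z',\Delta')$ an $L$-minimal model of $(Z,G_\red)$. By the
negativity lemma, $G$ is pulled back from a divisor on $Z'$ with support
$\Delta'$. By Lemma~\ref{hodge}, $K_{Z'}+\Delta'\equiv bL$. Since $n(L)=3$,
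(M3) gives $b\le0$. We claim that
\begin{equation}\label{lineq}
K_{Z'}+\Delta'\sim_\Q bL .
\end{equation}

The difference is torsion on the normalization of each component of
$\Delta'$, by adjunction, abundance for lc surfaces \cite{Ta} and (T). On a
common resolution $W$, it is therefore torsion on the normalization of each
component of $G$. If it is not torsion on $W$, a non-zero abelian
subvariety of $\Pic^0(W)$ restricts trivially to all these normalizations.
Dually, a non-constant morphism from $W$ to an abelian variety contracts
each component of $G$ to a point. The pull-back $M$ of an ample divisor
then has $M\cdot\alpha=0$. By Lemma~\ref{hodge}, $L$ is numerically
proportional to $M$, contradicting $n(L)=3$. This proves \eqref{lineq}.

By \eqref{mm} and \eqref{lineq}, every homomorphism
$\ell\colon\Pic(Y)\to\Q$ vanishing on null primes satisfies
$\ell(K_{Y'})=b\,\ell(L)$. Theorem~\ref{cbf}(2) again excludes
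$\ell(L)=-1$.

{\em Step 3}: $\nu(L)\ne1$.

By Step 2 we may take $L\sim_\Q G-G^-$. Both $G$ and $G^-$ are numerical
multiples of $L$. Call a prime divisor {\em trivial} if $L$ is numerically
trivial on it. A trivial prime is either contained in, or disjoint from,
any effective divisor numerically proportional to $L$. In particular
$G\cap G^-=\emptyset$, so $G\sim_\Q L$ near $G$.

Let $(Z',\Delta')$ be as in Step 2, for $Y'=Y$ and this $G$. Outside
$\Delta'$ the threefold $Z'$ is terminal, so its singularities there are
isolated. Take a resolution $V_0\to Z'$ which is an isomorphism over the
smooth locus. Its exceptional divisors are trivial. By \eqref{lineq}, some
$p^bmK_{V_0}$, with $p\nmid m$, has a rational section $\theta$ whose zeros
and poles are trivial primes. Let $\Sigma$ be their union with the support
of $G$.

Write $\theta=h\theta_0^m$, with $\theta_0$ a rational section of
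$p^bK_{V_0}$. The normalization of $V_0$ in $k(V_0)(h^{1/m})$ is \'etale
outside $\Sigma$. Let $V$ be a log resolution of it which is unchanged over
the complement of $\Sigma$. Then $h^{1/m}\theta_0$ is a rational section of
$p^bK_V$ whose zeros and poles are trivial.

Take a connected component of the pull-back of $G$ to $V$, and rescale it
to a primitive integral divisor $G_0$. It is nef and numerically trivial on
its components, hence numerically proportional to $L$ by
Lemma~\ref{hodge}. The bundle $\cO_{G_0}(G_0)$ is torsion by (T). Every
trivial prime which meets $G_0$ is one of its components. So $G_0$ has all
the properties listed in (M4), a contradiction.

{\em Step 4}: From now on $\nu(L)=2$. We construct a smooth base $W$ and
an effective Cartier divisor $G_W$ with $G_W\cdot L\equiv c'L^2$, such that
$h^0(G_W,mL)$ is unbounded for divisible $m$.

We have $G\cdot L\equiv cL^2$, and after a blow-up $G$ has simple normal
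crossings. Let $(Z,\Delta)$ be an $L$-minimal model of $(Y,G_\red)$. The
push-forward $G_Z$ has support $\Delta$ and satisfies
$G_Z\cdot L\equiv cL^2\not\equiv0$. The nef divisor $K_Z+\Delta+tL$ has
degree zero on $G_Z\cdot L$. So on the normalization $S$ of each component
of $\Delta$ we have
$$
(K_S+\Diff)\cdot L=0,\qquad (L|_S)^2=0 .
$$
If $L|_S\not\equiv0$, which holds for at least one $S$, then $L|_S$ is
semi-ample by Lemma~\ref{surf}. It defines a contraction $S\to C_S$ onto a
curve. The double curves of $\Delta$ appear in $\Diff$ with coefficient
one. So the horizontal ones have total degree at most two over $C_S$.

Let $\tilde C$ be the disjoint union, over all such $S$, of the normalized
horizontal double curves of $S$. It carries two involutions, both acting on
a fixed multiple of $L|_{\tilde C}$, which is ample. The first, $\sigma_1$,
exchanges the two copies of each double curve. The second, $\sigma_2$, is
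the covering involution over $C_S$, or the identity where the degree is
one.

We claim that $\sigma_1\sigma_2$ has finite order on this line bundle. Let
$\sigma$ be a power of it which preserves a component $C_0$. At a fixed
point, $\sigma$ acts on the fibre by the monodromy of $L$ around a closed
chain of $L$-trivial curves. This is a root of unity by (T). It thus
suffices to show that $\sigma$ has finite order on $C_0$. In positive genus
this holds because $\sigma$ preserves an ample line bundle. In
characteristic $p$, an automorphism of $\mathbb P^1$ has finite order or is
conjugate to $z\mapsto az$. In the latter case the ratio of its multipliers
at $0$ and $\infty$ is a non-zero power of $a$, so $a$ is a root of unity.

The two involutions therefore generate a finite group. Take norms, under
this group, of sections of multiples of $L|_{\tilde C}$. They descend to
sections on the curves $C_S$ which agree along the horizontal double curves.
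If $S$ has no such curve, any section on $C_S$ may be used. We may require
all these sections to vanish on a prescribed finite set. We choose it to
contain the images of the vertical double curves, and of the finitely many
points at which the normalization of $\Delta$ makes further identifications.
Extend the sections by zero on the components where $L\equiv0$. By (D),
suitable powers descend to a Cartier multiple of $G_Z$. Varying the zeros,
we obtain two such sections of the same degree with non-constant ratio on
some component.

Let $G_W$ be the pull-back of this Cartier divisor to a common resolution
$W$ of $Y$ and $Z$. Monomials in the two sections show that $h^0(G_W,mL)$
is unbounded.

{\em Step 5}: $\kappa(L)\ge1$. We follow Kawamata's use of Riemann--Roch
\cite{Ka}; see also \cite{Xu2}.

For a fixed divisor $E$ on $W$, the numbers $h^2(W,mL+E)$ are bounded.
Indeed, by Fujita vanishing they are at most $h^1(S,mL+E+S)$, for a fixed
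sufficiently ample smooth surface $S$. These are bounded because $L|_S$ is
nef and big.

Since $L^3=K_W\cdot L^2=0$ and $G_W\cdot L\equiv c'L^2$, Riemann--Roch
shows that $\chi(G_W,mL)$ is constant. By Step 4, $h^1(G_W,mL)$ is
unbounded. The exact sequence
$$
H^1(W,mL)\to H^1(G_W,mL)\to H^2(W,mL-G_W)
$$
shows that $h^1(W,mL)$ is unbounded.

The Euler characteristic of $mL$ does not depend on the smooth model
\cite{CR}. We compute it on a resolution $W_0$ of an $L$-minimal model of
$(Y,0)$, chosen to be an isomorphism over the smooth locus. That model is
terminal, so the exceptional divisors lie over points. Lemma~\ref{hodge}
then gives $K_{W_0}^2\cdot L=0$. The sheaf $\Omega_{W_0}$ is pure for
$\alpha=L^2$, because $W_0$ and $Y$ differ only along null primes.
Bogomolov's inequality for strongly semistable sheaves
\cite[Theorem 3.2]{Lr} gives $3c_2(W_0)\cdot L\ge K_{W_0}^2\cdot L=0$.
Hence
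$$
\chi(W,mL)=\frac m{12}\,c_2(W_0)\cdot L+\chi(\cO_W)\ge\chi(\cO_W).
$$
So $h^0\ge\chi+h^1-h^2$ is unbounded.

{\em Step 6}: Resolve a pencil in some $|mL|$ and take its Stein
factorization. We may assume that this gives a fibration of $W$ over a
curve. Its general fibre $S$ is integral and nef, with $S\cdot L^2=0$. By
Lemma~\ref{hodge}, $S\cdot L$ is numerically a multiple of $L^2$, so
$(K_W+S)\cdot S\cdot L=0$. On a resolution $\tilde S$ we get
$K_{\tilde S}\cdot L\le0$ and $L^2=0$. By Lemma~\ref{surf}, $\tilde S$ is
covered by $L$-trivial curves. This contradicts $n(L)=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{tors}, Lemma~\ref{desc} applies to $K+B$. This settles the
case $n\le1$. Let $n=2$. If $L$ is not big, Theorem~\ref{cbf}(1) gives a
smooth base with $K\cdot L=0$, and Lemma~\ref{surf} contradicts $n(L)=2$.
So $L$ is big, and $K+B$ is semi-ample by Lemma~\ref{desc}. If $n=3$ and
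$p>3$, then $L$ is big by Theorem~\ref{three}, and therefore
$\kappa(K+B)=\nu(K+B)=3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} Ambro, F., {\em The nef dimension of log minimal models},
arXiv:math/0411471.

\bibitem{nr} Bauer, T., et al., {\em A reduction map for nef line bundles},
Complex geometry (G\"ottingen, 2000), Springer, 2002, 27--36.

\bibitem{Be} Berkovich, V., {\em Spectral theory and analytic geometry over
non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{BWX} Bernasconi, F.; Witaszek, J.; Xu, Z., {\em Abundance for
threefolds in characteristic $p>42$}, arXiv:2610.10439.

\bibitem{BS} Bhatt, B.; Scholze, P., {\em Projectivity of the Witt vector
affine Grassmannian}, Invent. Math. {\bf 209} (2017).

\bibitem{Bi} Birkar, C., {\em Existence of flips and minimal models for
3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016).

\bibitem{BW} Birkar, C.; Waldron, J., {\em Existence of Mori fibre spaces
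for 3-folds in char $p$}, Adv. Math. {\bf 313} (2017).

\bibitem{BLR} Bosch, S.; L\"utkebohmert, W.; Raynaud, M., {\em N\'eron
models}, Springer, 1990.

\bibitem{CTX} Cascini, P.; Tanaka, H.; Xu, C., {\em On base point freeness
in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015).

\bibitem{CR} Chatzistamatiou, A.; R\"ulling, K., {\em Higher direct images
of the structure sheaf in positive characteristic}, Algebra Number Theory
{\bf 5} (2011).

\bibitem{CoP} Codogni, G.; Patakfalvi, Zs., {\em Positivity of the CM line
bundle for families of K-stable klt Fano varieties}, Invent. Math.
{\bf 223} (2021).

\bibitem{CP} Cossart, V.; Piltant, O., {\em Resolution of singularities of
threefolds in positive characteristic I, II}, J. Algebra {\bf 320} (2008),
{\bf 321} (2009).

\bibitem{EP} Ejiri, S.; Patakfalvi, Zs., {\em The
Demailly--Peternell--Schneider conjecture is true in positive
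characteristic}, preprint, 2023.

\bibitem{Ek} Ekedahl, T., {\em Foliations and inseparable morphisms}, Proc.
Sympos. Pure Math. {\bf 46}, Part 2 (1987).

\bibitem{FZ} Fan, J.; Zhang, L., {\em The structure of varieties with nef
anticanonical divisor in positive characteristic}, arXiv:2611.19691.

\bibitem{HW} Hacon, C.; Witaszek, J., {\em The minimal model program for
threefolds in characteristic five}, Duke Math. J. {\bf 171} (2022).

\bibitem{HX} Hacon, C.; Xu, C., {\em On the three dimensional minimal model
program in positive characteristic}, J. Amer. Math. Soc. {\bf 28} (2015).

\bibitem{HL} Han, J.; Liu, W., {\em On numerical nonvanishing for
generalized log canonical pairs}, Doc. Math. {\bf 25} (2020).

\bibitem{HJL} Hu, Z.; Ji, Y.; Liu, K., {\em Log abundance via
pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem{Ka} Kawamata, Y., {\em Abundance theorem for minimal threefolds},
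Invent. Math. {\bf 108} (1992), 229--246.

\bibitem{KMM} Kawamata, Y.; Matsuda, K.; Matsuki, K., {\em Introduction to
the minimal model problem}, Adv. Stud. Pure Math. {\bf 10} (1987), 283--360.

\bibitem{Ke} Keel, S., {\em Basepoint freeness for nef and big line bundles
in positive characteristic}, Ann. of Math. {\bf 149} (1999).

\bibitem{Ko} Koike, T., {\em Ueda theory for compact curves with nodes},
Indiana Univ. Math. J. {\bf 66} (2017).

\bibitem{Kol} Koll\'ar, J., {\em Rational curves on algebraic varieties},
Springer, 1996.

\bibitem{La} Lang, S., {\em Fundamentals of Diophantine geometry},
Springer, 1983.

\bibitem{Lr} Langer, A., {\em Semistable sheaves in positive
characteristic}, Ann. of Math. {\bf 159} (2004).

\bibitem{OA1} OpenAI, {\em Log abundance in characteristic zero}, preprint,
September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, {\em Log abundance in numerical dimension one for
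threefolds in positive characteristic}, preprint, October 2026,
github.com/openai/math. The statement (M4) is proved in the companion
manuscript cited there.

\bibitem{RR} Ramanan, S.; Ramanathan, A., {\em Some remarks on the
instability flag}, T\^ohoku Math. J. {\bf 36} (1984).

\bibitem{Re} Rees, D., {\em Izumi's theorem}, Commutative algebra
(Berkeley, 1987), Springer, 1989.

\bibitem{SB} Shepherd-Barron, N., {\em Miyaoka's theorems on the generic
seminegativity of $T_X$ and on the Kodaira dimension of minimal regular
threefolds}, Ast\'erisque {\bf 211} (1992).

\bibitem{Ta} Tanaka, H., {\em Minimal models and abundance for positive
characteristic log surfaces}, Nagoya Math. J. {\bf 216} (2014).

\bibitem{Te} Temkin, M., {\em Metrization of differential pluriforms on
Berkovich analytic spaces}, Nonarchimedean and tropical geometry,
Springer, 2016.

\bibitem{To} Totaro, B., {\em Moving codimension-one subvarieties over
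finite fields}, Amer. J. Math. {\bf 131} (2009).

\bibitem{Wa} Waldron, J., {\em The LMMP for log canonical 3-folds in
characteristic $p>5$}, Nagoya Math. J. {\bf 230} (2018).

\bibitem{Wi} Witaszek, J., {\em On the canonical bundle formula and log
abundance in positive characteristic}, Math. Ann. {\bf 381} (2021).

\bibitem{Xu1} Xu, Z., {\em Note on the 3-dimensional log canonical
abundance in characteristic $>3$}, arXiv:2212.04039.

\bibitem{Xu2} Xu, Z., {\em Abundance for threefolds in positive
characteristic when $\nu=2$}, preprint, 2023.

\end{thebibliography}
\end{document}
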